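\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]

\begin{document}
\title[Partial regularity]{Partial regularity for nonconcave equations with subquadratic ellipticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lipschitz viscosity solutions of a smooth fully nonlinear elliptic equation
are shown to be smooth on an open dense set, with a Hessian bound on a ball of
definite size, once the ellipticity ratio grows more slowly than the square of
the Hessian. No concavity of the equation or semiconvexity of the solution is
assumed. A Riccati inequality and an overlap of upper and lower contact sets
take the place of the Krylov--Safonov theory. For the special Lagrangian
equation, which is borderline, the Hessian bound holds in all dimensions and
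phases under an explicit bound on the gradient.
\end{abstract}
\maketitle

\section{Introduction}

This paper establishes partial regularity for the fully nonlinear equation
\begin{equation}
F(D^2u,Du,u,x)=0 \label{E}
\end{equation}
when neither concavity nor uniform ellipticity is available. Throughout,
$F(M,p,z,x)$ is smooth on
$\operatorname{Sym}(n)\times\mathbb{R}^n\times\mathbb{R}\times\mathbb{R}^n$,
the matrix $(F_{ij})=(\partial F/\partial M_{ij})$ is positive definite, and
repeated indices are summed. The only structure condition is
\begin{equation}
\frac{F_{ii}+|F_p|+|F_z|+|F_x|}{F_{ij}M_{ik}M_{jk}}\longrightarrow 0
\quad\text{as }|M|\to\infty\text{ along }\{F=0\}, \label{B}
\end{equation}
locally uniformly in $(p,z,x)$. For $F=F(M)$, it holds whenever the ratio of
the largest to the smallest eigenvalue of $(F_{ij})$ is $o(|M|^2)$.

\begin{thm}\label{thm:main}
Let $u$ be a Lipschitz viscosity solution of \eqref{E} on
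$B_R\subset\mathbb{R}^n$, where $F$ satisfies \eqref{B}. Then $u$ is smooth on
an open dense subset of $B_R$. Moreover, there is a ball
$B_\rho(x_0)\subset B_R$ on which $u$ is smooth and
\[
|D^2u|\le C,
\]
where $\rho>0$ and $C$ depend only on $F$, $R$, and a bound for
$\|u\|_{C^{0,1}(B_R)}$.
\end{thm}

Let $\mathcal{R}$ be the largest open set on which $u$ is smooth. The proof
also shows that the singular set hides no slopes. If $U\subset B_R$ is open
and $u$ is differentiable at $x\in U$, then
\begin{equation}
Du(x)\in\overline{\operatorname{conv}}\ Du(U\cap\mathcal{R}). \label{hull}
\end{equation}
For example, a solution that is locally constant on $\mathcal{R}$ is constant.

A model family, in terms of the eigenvalues $\lambda_i$ of $D^2u$, is
\begin{equation}
\sum_{i=1}^n f(\lambda_i)=\psi(Du,u,x),\qquad
f'(\lambda)=(1+\lambda^2)^{-\beta}, \label{model}
\end{equation}
with $\psi$ smooth. Condition \eqref{B} holds for every $0<\beta<1$. When
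$\beta>1/2$ the function $f$ is bounded, and a lower bound for the Hessian need
not give an upper one. The endpoint $\beta=1$ contains the special Lagrangian
equation
\begin{equation}
\sum_{i=1}^n\arctan\lambda_i=\Theta. \label{SL}
\end{equation}
There \eqref{B} can fail, but part of the conclusion survives.

\begin{thm}\label{thm:SL}
Let $u$ be a Lipschitz viscosity solution of \eqref{SL} on
$B_R\subset\mathbb{R}^n$, with any $n\ge2$ and any constant phase $\Theta$.
Suppose that
\[
\|Du\|_{L^\infty(B_R)}\le\gamma R\quad\text{for some }0<\gamma<\frac1{\sqrt{n-1}}.
\]
Then on some ball of radius $c(n,\Theta,\gamma)R$ in $B_R$, the solution is
smooth and $|D^2u|\le C(n,\Theta,\gamma)$.
\end{thm}

For concave equations, even quadratic growth of the ellipticity ratio is
compatible with full regularity. The leading example is $\sigma_2(D^2u)=1$. Its
interior Hessian estimate is due to Warren--Yuan \cite{WY} in dimension three,
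to Shankar--Yuan for semiconvex solutions \cite{SY1} and in dimension four
\cite{SY2}, and to Li--Wu \cite{LW} in general. Without concavity,
singularities occur already for uniformly elliptic equations; see
Nadirashvili--Tkachev--Vl\u{a}du\c{t} \cite{NTV}. So the ball in Theorem
\ref{thm:main} cannot in general be prescribed.

By Savin's small perturbation theorem \cite{S}, a solution is smooth near any
point where it is twice differentiable. The problem is to find such points.
For uniformly elliptic equations almost every point will do, by Trudinger
\cite{T}, and Armstrong--Silvestre--Smart \cite{ASS} bounded the dimension of
the singular set by $n-\varepsilon$. For nonuniformly elliptic equations, such
points have come from some convexity of the solution, through Alexandrov's
theorem and its extensions in Chaudhuri--Trudinger \cite{CT} and \cite{SY2}. We
know of no earlier result that gives even one regular point for a general
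Lipschitz solution of \eqref{model} with $1/2<\beta<1$.

For \eqref{SL} with subcritical phase $|\Theta|<(n-2)\pi/2$, singular solutions
were found by Nadirashvili--Vl\u{a}du\c{t} \cite{NV} and Wang--Yuan \cite{WdY}.
Mooney--Savin \cite{MSa} constructed Lipschitz ones whose gradient graphs are
not minimal, so minimal surface theory does not apply to general viscosity
solutions. The recent regularity theorems of Mooney--Shankar \cite{MSh}, Fan
\cite{F}, and Bhattacharya--Orriols--Skorobogatova \cite{BOS} start from a
one-sided or two-sided Hessian bound.

The denominator in \eqref{B} is the good term in Bernstein's gradient
estimate, of which Barles \cite{B} gave a viscosity version. We use it to
bound the \emph{Hessian} at the points where $|Du|^2$ is touched from above by
a paraboloid. Since $|Du|^2$ is only measurable, it is replaced by
$(u^t-u_t)/t$, where $u^t$ and $u_t$ are the sup- and inf-convolutions of $u$.
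At a contact point, the Riccati inequality in Proposition \ref{prop:Ric} bounds
the Hessians of both convolutions independently of $t$. The contact set then
has a definite measure, by Proposition \ref{prop:meas}. This step follows the
use of the Alexandrov maximum principle for regularized solutions by Jensen
\cite{J} and Trudinger \cite{T}.

Each contact point yields one point where $u$ is touched from above and
another, $O(t)$ away, where it is touched from below. The touching paraboloids
are not controlled as $t\to0$, so one cannot pass to the limit pointwise.
Proposition \ref{prop:overlap} passes to the limit in measure instead, and
shows that the two kinds of points coincide on a set of positive measure. The
theorems follow in Section \ref{sec:proof}.

We have not been able to remove the gradient restriction from Theorem
\ref{thm:SL}, which would give dense regularity for \eqref{SL}. Nor do we know
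whether the singular set in Theorem \ref{thm:main} has measure zero.

\section{Preliminaries}

Condition \eqref{B} is not assumed in this section. Let $u$ be a viscosity
solution of \eqref{E} near $\overline B_{1+2\sigma}$, where $\sigma>0$, with
Lipschitz constant at most $L>0$. We write $|M|$ for the operator norm and
$J=(p,z,x)$ for the lower order variables. They will range over the compact
convex set
\[
\mathcal{K}=\{|p|\le2L,\ |z|\le\|u\|_{L^\infty},\ |x|\le1+2\sigma\}.
\]
Constants $C$ and $c$ are positive and independent of the small parameter
$t>0$.

For $\xi\in B_{1+\sigma}$ and $2Lt<\sigma$, set
\[
u^t(\xi)=\max_x\Big[u(x)-\frac{|x-\xi|^2}{2t}\Big],\qquad
u_t(\xi)=\min_x\Big[u(x)+\frac{|x-\xi|^2}{2t}\Big],
\]
with $x\in\overline B_{1+2\sigma}$. The extrema are attained within distance
$2Lt$ of $\xi$, the functions $|\xi|^2/2+tu^t$ and $|\xi|^2/2-tu_t$ are convex,
and
\begin{equation}
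0\le u^t-u_t\le tL^2. \label{gap}
\end{equation}
Where $u^t$ and $u_t$ are differentiable, the extremal points are
\[
x^+(\xi)=\xi+tDu^t(\xi),\qquad x^-(\xi)=\xi-tDu_t(\xi),
\]
and we put
\[
J^+=\big(Du^t(\xi),u(x^+),x^+\big),\qquad J^-=\big(Du_t(\xi),u(x^-),x^-\big).
\]
Both belong to $\mathcal{K}$.

By Alexandrov's theorem, at almost every $\xi$ both convolutions have second
order expansions, and their gradients have the corresponding first order
expansions. Call such a point \emph{good}, and write
\[
X=D^2u^t(\xi)\ge-I/t,\qquad Y=D^2u_t(\xi)\le I/t.
\]
At a good point, the equation gives
\begin{equation}
\begin{aligned}
F\big(X'(I+tX')^{-1},J^+\big)&\ge0\quad\text{for all }X'>X,\\
F\big(Y'(I-tY')^{-1},J^-\big)&\le0\quad\text{for all }Y'<Y.
\end{aligned}\label{jets}
\end{equation}
To see the first line, let $P$ be the quadratic with Hessian $X'$ that touches
$u^t$ from above at $\xi$. As $I+tX'>0$, the function
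\[
Q(x)=\min_{\eta\in\mathbb{R}^n}\Big[P(\eta)+\frac{|x-\eta|^2}{2t}\Big]
\]
is a quadratic with $D^2Q=X'(I+tX')^{-1}$ and $DQ(x^+)=Du^t(\xi)$. The
minimizer $\eta(x)$ is affine and $\eta(x^+)=\xi$. So for $x$ near $x^+$,
\[
u(x)\le u^t(\eta(x))+\frac{|x-\eta(x)|^2}{2t}\le Q(x),
\]
with equality at $x^+$. The second line of \eqref{jets} is symmetric.

Now fix $\kappa,\varepsilon>0$ with
\begin{equation}
L^2+\varepsilon<\kappa, \label{kappa}
\end{equation}
and define
\[
w_t(\xi)=\frac{u^t(\xi)-u_t(\xi)}{t}-\kappa|\xi|^2 .
\]
The \emph{contact set} $A_t$ consists of the points that maximize
$w_t(\xi)+q\cdot\xi$ over $\overline B_1$ for some $|q|\le\varepsilon$. By
\eqref{gap} and \eqref{kappa}, this function is nonnegative at $0$ and negative
on $\partial B_1$. Hence $A_t$ is a compact subset of $B_1$.

At a point of $A_t$, the function $u^t-u_t$ is touched from above on $B_1$ by a
quadratic with Hessian $2\kappa tI$. Since $u^t$ and $-u_t$ are semiconvex,
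each of them is touched there from both sides on $B_1$ by paraboloids of
opening $C/t$. Consequently $Du^t$ and $Du_t$ exist and are Lipschitz on $A_t$,
with constants depending on $t$. This justifies the uses of the area formula
below. At a good point of $A_t$, the maximum conditions read
\begin{equation}
X\le Y+2\kappa tI,\qquad |Du^t-Du_t|\le(2\kappa+\varepsilon)t. \label{max}
\end{equation}
Together with $|x^+-x^-|\le4Lt$, they give
\begin{equation}
|J^+-J^-|\le Ct. \label{J}
\end{equation}

\subsection{Riccati inequality}

The first step is a form of Bernstein's computation for $|Du|^2$ that requires
no derivatives of $u$. Set $\kappa'=\kappa+\varepsilon$.

\begin{prop}\label{prop:Ric}
Let $\kappa't^2\le1$, and let $\xi\in A_t$ be good. Then there are
$s\in[-t,t]$, $J\in\mathcal{K}$, and $M\in\operatorname{Sym}(n)$ with $I+sM>0$,
such that
\begin{equation}
F(M,J)=0,\qquad |J-J^-|+\big|X-M(I+sM)^{-1}\big|\le Ct, \label{near}
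\end{equation}
and, at $(M,J)$,
\begin{equation}
F_{ij}M_{ik}M_{jk}\le\kappa'F_{ij}\big((I+sM)^2\big)_{ij}
+C\big(|F_p|+|F_z|+|F_x|\big). \label{Ric}
\end{equation}
\end{prop}

\begin{proof}
\textit{Step 1. A path from the upper jet to the lower jet.}

For $-t\le s\le t$, let
\[
N_s=X+\varepsilon tI-\kappa'(s+t)I .
\]
By \eqref{max},
\begin{equation}
N_{-t}>X\ge-I/t,\qquad N_t\le Y-\varepsilon tI<Y\le I/t. \label{ends}
\end{equation}
Use the first bound when $s<0$ and the second when $s>0$. In both cases,
\[
I-sN_s>\Big[1-\frac{|s|}{t}-\kappa'|s|(t-|s|)\Big]I
=(t-|s|)\Big(\frac1t-\kappa'|s|\Big)I\ge0 .
\]
Thus $M(s)=N_s(I-sN_s)^{-1}$ is smooth on $[-t,t]$, and
\[
I+sM=(I-sN_s)^{-1}>0,\qquad N_s=M(I+sM)^{-1}.
\]
All these matrices commute. Differentiating their eigenvalues gives the
Riccati equation
\begin{equation}
M'=M^2-\kappa'(I+sM)^2. \label{ODE}
\end{equation}
Let $J(s)\in\mathcal{K}$ be affine in $s$, with $J(-t)=J^+$ and $J(t)=J^-$.
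Then $|J'|\le C$ by \eqref{J}.

\textit{Step 2. Crossing the level set.}

Put $g(s)=F(M(s),J(s))$. From \eqref{jets} and \eqref{ends} we have
$g(-t)\ge0\ge g(t)$. Let $s$ be the largest number in $[-t,t]$ such that
$g\ge0$ on $[-t,s]$. Then $g(s)=0$. If $s>-t$, then $g\ge0$ to the left of $s$.
If $s=-t$, then $g$ is negative at points arbitrarily close to $s$ on the
right. Either way, $g'(s)\le0$.

Take $M=M(s)$ and $J=J(s)$. By \eqref{ODE} and $|J'|\le C$, the inequality
$g'(s)\le0$ implies \eqref{Ric}. Finally, \eqref{near} follows from \eqref{J}
and $|X-N_s|\le Ct$.
\end{proof}

\subsection{Measure of the contact set}

The next two propositions are proved under the following hypothesis, which
will be deduced from \eqref{Ric} in Section \ref{sec:proof}:
\begin{equation}
\begin{gathered}
\text{for all small $t$ and all good $\xi\in A_t$, the matrix in Proposition
\ref{prop:Ric}}\\
\text{satisfies $|M|\le K$, with $K$ independent of $t$ and $\xi$.}
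\end{gathered}\label{H}
\end{equation}

\begin{prop}\label{prop:meas}
Assume \eqref{H}. For small $t$,
\begin{equation}
|X|+|Y|\le C,\qquad |X-Y|\le Ct \label{XY}
\end{equation}
at every good point of $A_t$, and $|A_t|\ge c$.
\end{prop}

\begin{proof}
By \eqref{near} and \eqref{H}, $|X-M|\le Ct$. So by \eqref{max}, the matrix
$D=Y-M+C_1tI$ is nonnegative for a suitable $C_1$. Let $d$ be its largest
eigenvalue, with unit eigenvector $v$. Then
\[
Y\ge M-C_1tI+\min(d,1)\,v\otimes v .
\]
Since $Y'(I-tY')^{-1}\ge Y'$ in \eqref{jets}, ellipticity gives
$F(Y,J^-)\le0$. On the compact set $\{|M|\le K+2\}\times\mathcal{K}$, we have
$(F_{ij})\ge cI$ and $|DF|\le C$. Therefore, by \eqref{near},
\[
0\ge F\big(M-C_1tI+\min(d,1)\,v\otimes v,\ J^-\big)\ge c\min(d,1)-Ct .
\]
For small $t$ this forces $d\le Ct$. Hence $|Y-M|\le Ct$, and \eqref{XY}
follows.

In particular, $D^2w_t=(X-Y)/t-2\kappa I$ is bounded almost everywhere on
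$A_t$, uniformly in $t$. As $Dw_t$ maps $A_t$ onto $\overline B_\varepsilon$,
the area formula yields
\[
|B_\varepsilon|\le\int_{A_t}|\det D^2w_t|\,d\xi\le C|A_t| . \qedhere
\]
\end{proof}

\subsection{Overlap of upper and lower contact sets}

Let $\Gamma^+$ be the set of points of $B_{1+2\sigma}$ at which some quadratic
touches $u$ locally from above. Define $\Gamma^-$ likewise from below. No bound
is imposed on the opening or on the neighborhood, so these sets do not depend
on $t$. Each is a countable union of compact sets, and
$x^\pm(A_t)\subset\Gamma^\pm$.

\begin{prop}[Overlap]\label{prop:overlap}
Assume \eqref{H}. Then $|A_t\setminus(\Gamma^+\cap\Gamma^-)|\to0$ as $t\to0$.
\end{prop}

\begin{proof}
The map $x^+$ is the gradient of the convex function $|\xi|^2/2+tu^t$. By
\eqref{XY}, for small $t$ its derivative $I+tX$ is positive definite, with
determinant at least $1/2$, at every good point of $A_t$. Moreover, $x^+$ is
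injective on these points. Indeed, a convex function with equal gradients at
two points is affine between them, and its Hessian at either point is then
degenerate. By the area formula,
\begin{equation}
|\{\xi\in A_t:x^+(\xi)\in E\}|\le2|E|\quad\text{for every Borel set }E.
\label{push}
\end{equation}

Given $\delta>0$, choose a compact $S\subset\Gamma^+$ with
$|\Gamma^+\setminus S|<\delta$. By \eqref{push}, we have $x^+(\xi)\in S$ for
all $\xi\in A_t$ outside a set of measure $2\delta$. These $\xi$ lie within
distance $2Lt$ of $S$. Hence
\[
|A_t\setminus\Gamma^+|\le2\delta+|\{0<\operatorname{dist}(\cdot,S)\le2Lt\}| .
\]
The last term tends to zero with $t$, because $S$ is compact. As $\delta$ is
arbitrary, $|A_t\setminus\Gamma^+|\to0$. The same argument, applied to
$|\xi|^2/2-tu_t$ and $x^-$, gives $|A_t\setminus\Gamma^-|\to0$.
\end{proof}

\noindent\textbf{Remark 2.1.} For uniformly elliptic equations, $\Gamma^+$ and
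$\Gamma^-$ meet because each has full measure. That is proved by raising the
opening of the paraboloids without bound, which uses ellipticity at
arbitrarily large Hessians. Above, quantitative ellipticity is used only on
$\{|M|\le K+2\}$.

\subsection{Small perturbations}

We recall Savin's theorem \cite{S}. Let $G(M,p,z,x)$ be nondecreasing in $M$,
with $G(0,0,0,x)=0$ for $x\in B_1$. Suppose that $G$ is uniformly elliptic and
bounded in $C^2$ on $\{|M|,|p|,|z|\le1\}\times B_1$. Then there is $c_0>0$,
depending only on $n$ and these bounds, such that every viscosity solution of
$G(D^2v,Dv,v,x)=0$ with $\|v\|_{L^\infty(B_1)}\le c_0$ satisfies
$\|v\|_{C^{2,\alpha}(B_{1/2})}\le1$. Here $\alpha\in(0,1)$ is fixed.

The following consequences are standard. We include the proofs in the form
needed.

\begin{prop}\label{prop:Savin}
\textup{(i)} Suppose $u$ has a second order expansion at $x_0$. Then there are
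$r,\delta,C>0$ such that every viscosity solution $\tilde u$ of \eqref{E} with
$|\tilde u-u|\le\delta$ on $B_r(x_0)$ is smooth on $B_{r/2}(x_0)$, with
$|D^2\tilde u|\le C$ there. In particular, $x_0\in\mathcal{R}$.

\textup{(ii)} Almost every point of $\Gamma^+\cap\Gamma^-$ lies in
$\mathcal{R}$.
\end{prop}

\begin{proof}
(i) Take $x_0=0$, and let $P$ be the Taylor quadratic of $u$. It satisfies
\eqref{E} at $0$. Consider the Dirichlet problem
\[
F\big(D^2P+D^2\varphi,\ DP(rx)+rD\varphi,\ P(rx)+r^2\varphi,\ rx\big)=0
\ \text{ in }B_2,\qquad\varphi|_{\partial B_2}=0 .
\]
For $r=0$ it is solved by $\varphi=0$, and the linearization is an elliptic
operator with constant coefficients and no lower order terms. The implicit
function theorem gives solutions $\varphi_r$ for small $r$, with
$\varphi_r\to0$ in $C^{2,\alpha}(\overline B_2)$. By Schauder theory they are
bounded in every $C^k(\overline B_1)$.

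The function
\[
v(x)=r^{-2}(\tilde u-P)(rx)-\varphi_r(x)
\]
then solves an equation that meets Savin's hypotheses uniformly in small $r$.
Since $u-P=o(|x|^2)$, we can fix $r$ and then $\delta$ so that
$\|v\|_{L^\infty(B_1)}\le c_0$. Savin's theorem and Schauder theory give (i).

(ii) At a point of $\Gamma^+\cap\Gamma^-$, the function $u$ is differentiable.
This set is a countable union of compact sets $S$, on each of which
\[
|u(y)-u(x)-Du(x)\cdot(y-x)|\le N|y-x|^2\quad\text{for }x\in S,\ |y-x|\le1/N,
\]
with $N=N(S)$. Whitney's extension theorem gives $h\in C^{1,1}$ that agrees
with $u$ to first order on $S$. Thus $|u-h|\le C\operatorname{dist}(\cdot,S)^2$
near $S$. Almost every $x\in S$ is a density point of $S$ at which $h$ has a
second order expansion. There $\operatorname{dist}(y,S)=o(|y-x|)$, so $u$ has
the same expansion, and (i) applies.
\end{proof}

Combining Propositions \ref{prop:meas}, \ref{prop:overlap} and
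\ref{prop:Savin}(ii), we see that \eqref{H} implies
\begin{equation}
\liminf_{t\to0}|A_t\cap\mathcal{R}|>0. \label{reg}
\end{equation}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:SL}}\label{sec:proof}

We start with Theorem \ref{thm:main}. Given any ball
$B_r(x_1)\Subset B_R$, replace $u$ by $r^{-2}u(x_1+rx)$. The rescaled equation
still satisfies \eqref{B}, and the new solution is defined near
$\overline B_{1+2\sigma}$ for some $\sigma>0$. Choose any $\kappa$ and
$\varepsilon$ as in \eqref{kappa}.

If $4\kappa't^2\le1$, then $\kappa'(I+sM)^2\le2\kappa'I+M^2/2$. So \eqref{Ric}
gives
\[
F_{ij}M_{ik}M_{jk}\le C\big(F_{ii}+|F_p|+|F_z|+|F_x|\big)
\]
at a point $(M,J)$ of $\{F=0\}$ with $J\in\mathcal{K}$. By \eqref{B}, such
matrices $M$ are bounded. This is \eqref{H}. Hence \eqref{reg} holds, and
$\mathcal{R}$ meets the given ball. We conclude that $\mathcal{R}$ is dense.

Next we prove the Hessian estimate. If it failed, there would be solutions
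$u_k$, bounded in $C^{0,1}(B_R)$, such that no ball of radius $1/k$ has $u_k$
smooth with $|D^2u_k|\le k$ on it. A subsequence converges uniformly to a
Lipschitz viscosity solution $u$. We have just shown that $u$ is smooth near
some point $x_0$. Proposition \ref{prop:Savin}(i) then makes $u_k$ smooth with
uniformly bounded Hessian on a fixed ball about $x_0$, for all large $k$ in
the subsequence. This contradiction finishes the proof of Theorem
\ref{thm:main}.

We turn to \eqref{hull}. The closed convex hull of a bounded set is the
intersection of the closed balls containing it. Also, subtracting a linear
function from $u$ leads to an equation that again satisfies \eqref{B}. After
rescaling a small ball in $U$ centered at $x$, it therefore suffices to show
\[
|Du(0)|\le\sup_{B_1\cap\mathcal{R}}|Du|
\]
when $u$ is differentiable at $0$. By \eqref{reg}, some compact set
$S\subset B_1\cap\mathcal{R}$ meets $A_t$ for all small $t$. Take
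$\xi_t\in S\cap A_t$. Comparing the maximum at $\xi_t$ with the value at $0$,
we get
\[
\frac{(u^t-u_t)(0)}{t}\le\frac{(u^t-u_t)(\xi_t)}{t}+\varepsilon .
\]
As $t\to0$, the quotient $(u^t-u_t)/t$ tends to $|Du|^2$ at every point of
differentiability, and uniformly on $S$. Thus
$|Du(0)|^2\le\sup_{B_1\cap\mathcal{R}}|Du|^2+\varepsilon$. Since $\varepsilon>0$
is arbitrary, \eqref{hull} follows.

It remains to prove Theorem \ref{thm:SL}. Equation \eqref{SL} is invariant under
the scaling $r^{-2}u(rx)$. Take $r<R$ so close to $R$ that $L=\gamma R/r$
satisfies $(n-1)L^2<1$. We can then choose $\kappa$ and $\varepsilon$ in
\eqref{kappa} with
\[
(n-1)\kappa'<1 .
\]
Here $(F_{ij})=(I+M^2)^{-1}$, and $F$ does not depend on $J$. Let $\mu_i$ be
the eigenvalues of the matrix $M$ in Proposition \ref{prop:Ric}. Since
$(1+s\mu)^2\le1+(t+t^2)(1+\mu^2)$, inequality \eqref{Ric} gives
\[
\sum_{i=1}^n\frac{\mu_i^2-\kappa'}{1+\mu_i^2}\le Ct .
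\]
Every term is at least $-\kappa'$. Keeping the one with the largest $|\mu_i|$,
we find
\[
\frac{|M|^2-\kappa'}{1+|M|^2}\le(n-1)\kappa'+Ct .
\]
For small $t$ the right side stays below a constant less than $1$, so \eqref{H}
holds. By \eqref{reg}, $u$ has a regular point.

The solutions of \eqref{SL} on $B_1$ with $u(0)=0$ and
$\|Du\|_{L^\infty}\le\gamma$ form a compact family under uniform convergence,
and each has a regular point. The compactness argument above provides the
constants $c(n,\Theta,\gamma)$ and $C(n,\Theta,\gamma)$ for $R=1$. Scaling gives
Theorem \ref{thm:SL} for all $R$.

\begin{thebibliography}{NTV}

\bibitem[ASS]{ASS} S. N. Armstrong, L. Silvestre, and C. K. Smart, Partial
regularity of solutions of fully nonlinear, uniformly elliptic equations.
Comm. Pure Appl. Math. 65 (2012), 1169--1184.

\bibitem[B]{B} G. Barles, A weak Bernstein method for fully nonlinear elliptic
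equations. Differential Integral Equations 4 (1991), 241--262.

\bibitem[BOS]{BOS} A. Bhattacharya, G. Orriols, and A. Skorobogatova, Sharp
partial regularity of Hamiltonian stationary and special Lagrangian graphs.
arXiv:2608.27324.

\bibitem[CT]{CT} N. Chaudhuri and N. S. Trudinger, An Alexsandrov type theorem
for $k$-convex functions. Bull. Austral. Math. Soc. 71 (2005), 305--314.

\bibitem[F]{F} Z. Fan, Geometric regularity for semi-convex viscosity
solutions to the special Lagrangian equation. arXiv:2609.07458.

\bibitem[J]{J} R. Jensen, The maximum principle for viscosity solutions of
fully nonlinear second order partial differential equations. Arch. Rational
Mech. Anal. 101 (1988), 1--27.

\bibitem[LW]{LW} Z. Li and K. Wu, Interior Hessian estimates for the quadratic
Hessian equation. arXiv:2608.23233.

\bibitem[MSa]{MSa} C. Mooney and O. Savin, Non $C^1$ solutions to the special
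Lagrangian equation. Duke Math. J. 173 (2024); arXiv:2303.14282.

\bibitem[MSh]{MSh} C. Mooney and R. Shankar, Semi-convex viscosity solutions
of the special Lagrangian equation. arXiv:2510.17202.

\bibitem[NTV]{NTV} N. Nadirashvili, V. Tkachev, and S. Vl\u{a}du\c{t}, A
non-classical solution to a Hessian equation from Cartan isoparametric cubic.
Adv. Math. 231 (2012), 1589--1597.

\bibitem[NV]{NV} N. Nadirashvili and S. Vl\u{a}du\c{t}, Singular solution to
special Lagrangian equations. Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 27
(2010), 1179--1188.

\bibitem[S]{S} O. Savin, Small perturbation solutions for elliptic equations.
Comm. Partial Differential Equations 32 (2007), 557--578.

\bibitem[SY1]{SY1} R. Shankar and Y. Yuan, Hessian estimate for semiconvex
solutions to the sigma-2 equation. Calc. Var. Partial Differential Equations
59 (2020), Paper No. 30.

\bibitem[SY2]{SY2} R. Shankar and Y. Yuan, Hessian estimates for the sigma-2
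equation in dimension four. Ann. of Math. 201 (2025), 489--513.

\bibitem[T]{T} N. S. Trudinger, On the twice differentiability of viscosity
solutions of nonlinear elliptic equations. Bull. Austral. Math. Soc. 39
(1989), 443--447.

\bibitem[WdY]{WdY} D. Wang and Y. Yuan, Singular solutions to special
Lagrangian equations with subcritical phases and minimal surface systems.
Amer. J. Math. 135 (2013), 1157--1177.

\bibitem[WY]{WY} M. Warren and Y. Yuan, Hessian estimates for the sigma-2
equation in dimension 3. Comm. Pure Appl. Math. 62 (2009), 305--321.

\end{thebibliography}
\end{document}
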